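\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[text={5.6in,8.3in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bm}{\mathbf m}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\title[Arnold diffusion and energy cascade for wave equations]{Arnold diffusion and a complete energy cascade for nonlinear wave equations on the circle}
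\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the wave equation
\[
u_{tt}-u_{xx}+V'(u)=0
\]
on a circle has smooth solutions whose Sobolev norms of every order above that of the energy tend to infinity. Here $V$ is any smooth double-well or pendulum potential that is quadratic near its hilltop, and the length of the circle avoids a countable set. Along these solutions the string flattens out while its nonconstant modes keep a fixed amount of energy, all of which escapes to infinite frequency. The same cascade occurs for some entire potentials arbitrarily $C^3$-close to that of the sine-Gordon equation. The proof treats the equation as an a priori unstable system with infinitely many actions, and builds a transition chain from Fourier coefficients of its scattering map.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{a priori unstable} Hamiltonian
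\begin{equation}\label{eq:apriori}
\tfrac12p^2+V(q)+G(I)+\epsilon h(p,q,I,\varphi,t)
\end{equation}
couples a pendulum to an integrable system. Since Arnold's example \cite{Arn64}, the basic question has been how far repeated excursions along the separatrix can carry the actions $I$. For generic analytic $h$, Chen and de la Llave \cite{CL22} obtained a drift whose size is independent of $\epsilon$. Delshams and Zhang \cite{DZ24} made the drift global: with one action, a generic perturbation moves $I$ across any prescribed interval. Their orbits climb an ``ascending ladder'' built from the scattering map of \cite{DLS08}.

For a Hamiltonian PDE on a compact domain, the actions are the intensities of the Fourier modes. Global diffusion then means that energy travels to arbitrarily high modes, so that the higher Sobolev norms of a smooth solution are unbounded. Whether this happens is a well-known problem, which Bourgain \cite{Bou00} posed for the nonlinear Schr\"odinger equation on tori.

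Unbounded orbits are known for several related models. Bourgain's examples \cite{Bou95,Bou96} use a spectrally defined linear part or a nonlocal nonlinearity. The cubic Szeg\H o equation \cite{GG17} and the resonant models of Hani \cite{Han14} are nonlocal, and the domain in \cite{HPTV15} is noncompact. For Schr\"odinger equations on tori with local nonlinearities, \cite{Kuk97,CKSTT10,GK15} give growth by a large but finite factor. Chaotic exchanges among finitely many modes of wave and beam equations are constructed in \cite{GGMP21}. Arnold's mechanism itself has been carried out in pendulum lattices with specially chosen couplings \cite{KLS14,GiG22}. As far as we know, no solution with unbounded Sobolev norms was known for an autonomous, energy-subcritical, semilinear wave or Schr\"odinger equation on a torus with a local nonlinearity.

In this paper we construct such solutions for
\begin{equation}\label{eq:wave}
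u_{tt}-u_{xx}+V'(u)=0,\qquad x\in\R/L\Z .
\end{equation}
The spatial mean of $u$ plays the part of the pendulum in \eqref{eq:apriori}, and the other Fourier modes supply the actions. For every double-well or pendulum potential that is quadratic near its hilltop, and all but countably many $L$, we find smooth solutions with
\[
\|u_x(t)\|_{H^{s-1}}+\|u_t(t)\|_{H^{s-1}}\longrightarrow\infty
\quad\text{as }t\to+\infty,\quad\text{for every }s>1 .
\]
In fact \emph{all} the energy of the nonconstant modes goes to infinite frequency. Other solutions accumulate on an open subset of an infinite-dimensional invariant sphere. We also obtain the cascade for real analytic equations close to the integrable sine-Gordon equation.

The hypothesis at the hilltop is used in an essential way. It makes the dynamics linear while the solution waits near the saddle. We do not treat polynomial potentials or the cubic Schr\"odinger equation, and we obtain no rate of growth.

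The proof has two parts.
\begin{itemize}
\item The center manifold of the saddle is foliated by invariant tori, and a transverse homoclinic orbit leads from one torus to another. By time reversal it can also be used backwards. Hence the closure of the set of tori that a given curve of initial data can reach is invariant under two torus actions: the rotations of the phases, and their conjugates by the scattering map.
\item Averaging the second action against a character of the first gives vector fields that change only one or two actions, with the first mode supplying or absorbing the energy. One family of these fields moves action from mode $k$ to mode $k+1$, at a rate that we compute for large $k$. This gives a ladder in frequency with no upper end.
\end{itemize}
Several ingredients have a history. The link between homoclinic orbits to a saddle-center and linear scattering goes back to \cite{Ler91,MHO92,Gro94}; see \cite{SZ03} for PDEs and \cite{ADGR26} for recent work with two centers. Using recurrence of the inner dynamics to shadow scattering maps is the method of \cite{GLS20}. Selecting one transition by means of rationally independent frequencies is an idea from quantum control \cite{CMSB09}. Apart from standard facts on local well-posedness, we quote only Kronecker's theorem, the transformation operators of Sturm--Liouville theory, and Mergelyan's theorem.

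\section{Formulation of the main result}

Let $\av{\cdot}$ denote the average over the circle. Equation \eqref{eq:wave} conserves the energy
\[
H=\av{\tfrac12u_t^2+\tfrac12u_x^2+V(u)} .
\]
We assume that $V\in C^\infty(\R)$ has the following two properties.
\begin{enumerate}
\item There are $\lambda>0$ and $0<\delta<1$ such that $V(u)=-\frac12\lambda^2u^2$ for $|u|\le\delta$.
\item One of the following holds:
\begin{enumerate}
\item (double well) for some $u_*>0$ we have $V<0$ on $(0,u_*)$ and $V(u_*)=0<V'(u_*)$;
\item (pendulum) $V$ is even, $2\pi$-periodic, and negative on $(0,2\pi)$.
\end{enumerate}
\end{enumerate}
In case (b) we regard $u$ as an angle, except in Section~\ref{sec:analytic}.

\begin{remark}
The potentials $\frac14u^4-\frac12u^2$ and $\cos u-1$ are $C^3$-limits of potentials of this kind. It is enough to cut off the terms of order four and higher near the hilltop.
\end{remark}

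\begin{definition}
A solution defined for all $t\ge0$ is a \emph{cascade of energy $\mu>0$} if $w=u-\av u$ satisfies, as $t\to+\infty$,
\[
\|(w,w_t)\|_{H^{3/4}\times H^{-1/4}}\to0,
\qquad
\tfrac12\av{w_t^2+w_x^2}\to\mu .
\]
\end{definition}

For a cascade, $w\to0$ uniformly in $x$. By interpolation,
\[
\|(w,w_t)\|_{H^s\times H^{s-1}}\to\infty\qquad\text{for every }s>1 .
\]

\begin{theorem}\label{thm:cascade}
Let $V$ satisfy \textup{(1)} and \textup{(2)}. For every $L>0$ outside a countable set there is $\mu_0>0$ with the following property. For each $\mu\in(0,\mu_0)$, equation \eqref{eq:wave} has a global $C^\infty$ solution with $H=\mu$ which is a cascade of energy $\mu$. Its initial data are trigonometric polynomials.
\end{theorem}

Let $n$ be the smallest integer with $2\pi n/L>\lambda$. Let $\Sigma_\mu\subset H^1\times L^2$ be the set of even, $L/n$-periodic data of mean zero with $\frac12\av{u_t^2+u_x^2-\lambda^2u^2}=\mu$. For small $\mu$ this is an invariant infinite-dimensional sphere in $\{H=\mu\}$.

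\begin{theorem}\label{thm:dense}
For $V$, $L$, $\mu$ as in Theorem~\ref{thm:cascade}, there is a $C^\infty$ solution whose $\omega$-limit set in $H^1\times L^2$ contains a nonempty relatively open subset of $\Sigma_\mu$.
\end{theorem}

\begin{theorem}\label{thm:analytic}
For every $L>0$ and $\epsilon>0$ there is a real entire function $\widetilde V$ with
\[
\|\widetilde V-(\cos u-1)\|_{C^3(\R)}<\epsilon
\]
such that $u_{tt}-u_{xx}+\widetilde V'(u)=0$ on $\R/L\Z$ has a cascade whose initial data are trigonometric polynomials.
\end{theorem}

\begin{remark}
In case (a) our solutions are bounded in $H^1\times L^2$. In Theorem~\ref{thm:analytic} we do not claim that $\widetilde V$ is periodic, and the mean of $u$ tends to $+\infty$, as for a rotating pendulum. All three theorems give solutions on higher-dimensional tori, depending on one space variable.
\end{remark}

\section{Geometric description of the cascade}

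\subsection{Homoclinic excursions and shadowing}

Fix an integer $n$ with $\kappa=2\pi n/L>\lambda$. We work in the invariant space of even functions of period $2\pi/\kappa$, and write
\[
u=q+w,\qquad w=\sum_{k\ge1}w_k\sqrt2\cos k\kappa x .
\]
Put
\[
\xi=\frac{q+\dot q/\lambda}2,\quad
\eta=\frac{q-\dot q/\lambda}2,\quad
\omega_k=\sqrt{k^2\kappa^2-\lambda^2},\quad
z_k=\frac{\omega_kw_k+i\dot w_k}{\sqrt{2\omega_k}} .
\]
The \emph{actions} are $I_k=|z_k|^2$. Let $X^r$ be the real Hilbert space of complex sequences with norm $|z|_r^2=\sum\omega_k^r|z_k|^2$. It corresponds to $(w,w_t)\in H^{(r+1)/2}\times H^{(r-1)/2}$. We write $\|z\|=|z|_1$, and $e_k$ for the $k$-th coordinate vector. Unless another space is named, topological notions refer to $X^1$.

The group $\T^{\mathbb N}$ acts by $(e^{i\theta}z)_k=e^{i\theta_k}z_k$. The orbit $\cT(z)$ is a compact torus, made of all points with the same actions as $z$.

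If $f_k$ are the Fourier coefficients of $f=V'(u)+\lambda^2u$, equation \eqref{eq:wave} becomes
\begin{equation}\label{eq:modes}
\ddot q=-\av{V'(u)},\qquad
\dot z_k=-i\omega_kz_k-\frac{if_k}{\sqrt{2\omega_k}} .
\end{equation}
Choose $r_0>0$ such that $|z|_{1/2}\le r_0$ implies $\sup|w|\le\delta/3$. In the box
\[
\cB=\{|\xi|\le\delta/3,\ |\eta|\le\delta/3,\ |z|_{1/2}\le r_0\}
\]
the equation is linear:
\begin{equation}\label{eq:linear}
\dot\xi=\lambda\xi,\quad\dot\eta=-\lambda\eta,\quad z(t)=e^{-i\omega t}z(0),
\qquad H=-2\lambda^2\xi\eta+\|z\|^2 .
\end{equation}
Thus $\{\xi=\eta=0\}\cap\cB$ is a normally hyperbolic invariant manifold, foliated by the tori $\cT(z)$.

Let $q_0(t)$ be the separatrix of $\ddot q=-V'(q)$ that leaves $0$ to the right. We normalize it by $q_0(0)=u_*$ in case (a) and $q_0(0)=\pi$ in case (b). For some $b>0$ we have $q_0(t)=be^{\lambda t}$ until this value reaches $\delta$. Fix $T>2$ with $be^{\lambda(2-T)}\le\delta/3$. The function
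\[
U(t)=V''(q_0(t))+\lambda^2
\]
is even. Both $U$ and $V'''(q_0)$ vanish for $|t|\ge T-2$. Neither vanishes identically, since $V$ is not quadratic on the range of $q_0$.

For $|\tau|<1$ and small $(\eta,z)\in\R\times X^{1/2}$, the \emph{excursion with data $(\tau,\eta,z)$} is the solution on $[-T,T]$ that starts at
\[
\bigl(be^{-\lambda(T+\tau)},\ \eta,\ e^{i\omega T}z\bigr).
\]
For $\eta=0$ and $z=0$ it is $q_0(t-\tau)$. We denote its final point by $(\xi^+,\eta^+,e^{-i\omega T}z^+)$. We only use data so small that the final point is interior to $\cB$, that $\eta^+\neq0$, and that $u>-\delta$ throughout.

The map $u\mapsto V'(u)$ is smooth on the algebra $H^{3/4}$ \cite[Ch.~5]{RS96}, and Duhamel's formula for \eqref{eq:modes} gains one derivative. Therefore $\xi^+$ and $\eta^+$ are smooth functions of the data, and so is
\[
\bigl(t\mapsto e^{i\omega t}z(t)-z\bigr)\in C([-T,T],X^{5/2}).
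\]
This last function vanishes when $z=0$. Hence
\begin{equation}\label{eq:gain}
|e^{i\omega t}z(t)-z|_{5/2}\le C|z|_{1/2},\qquad|t|\le T .
\end{equation}

For $\eta=0$ we write $z^+=z^+(\tau,z)$, and define the \emph{splitting function} $\Psi(\tau,z)=-2\lambda^2\xi^+\eta^+$. If $z\in X^1$, conservation of energy gives
\begin{equation}\label{eq:Psi}
\Psi(\tau,z)=\|z\|^2-\|z^+(\tau,z)\|^2 .
\end{equation}
When $\Psi(\tau,z)=0$, we have $\xi^+=0$, and the excursion extends to an orbit going from $\cT(z)$ to $\cT(z^+)$. We call $(\tau,z)$ a \emph{transverse homoclinic from $z$ to $z^+$} if $z\in X^1$, $\Psi(\tau,z)=0$ and $\partial_\tau\Psi(\tau,z)\ne0$.

\begin{definition}
A \emph{thread} is a continuous path $\gamma:[0,1]\to\cB$ with $\xi=0$ at $\gamma(0)$ and $\xi>0$ at its other points. Its \emph{tip} is the $z$-component of $\gamma(0)$. A \emph{crossing} is a path in the interior of $\cB$ at whose two ends $\xi$ has opposite signs. Every crossing contains a thread.

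A \emph{descendant} of a path is the image of a subpath under the time-$t$ map, $t\ge0$, provided that the connecting orbit segments consist of stays in $\cB$ and excursions.

Let $\cO\subset X^1$ be an open union of tori. A descendant, or a transverse homoclinic, is \emph{inside $\cO$} if the $z$-components of the corresponding orbit segments lie in $\cO$.
\end{definition}

The following shadowing statement is proved in Appendix~\ref{sec:shadowing}.

\begin{proposition}\label{prop:shadow}
Suppose that the $\omega_k$ are rationally independent, and that there is a transverse homoclinic from $z$ to $z^+$ inside $\cO$. For every $\epsilon>0$ there is $\epsilon'>0$ with the following property. Every thread whose tip is within $\epsilon'$ of $\cT(z)$ has a descendant inside $\cO$, reached after one excursion, which is a crossing with $z$-component within $\epsilon$ of $\cT(z^+)$.
\end{proposition}

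\subsection{Conditions on the separatrix and the scattering map}

Along $q_0$, the linearized equation for mode $k$ is
\begin{equation}\label{eq:var}
\ddot w+(\omega_k^2+U(t))w=0 .
\end{equation}
A real solution equal to $(\zeta e^{-i\omega_kt}+\bar\zeta e^{i\omega_kt})/\sqrt{2\omega_k}$ for $t\le-T$ has the same form for $t\ge T$, with $\zeta$ replaced by $\alpha_k\zeta+\beta_k\bar\zeta$. We call these the incoming and outgoing amplitudes. Conservation of the Wronskian gives $|\alpha_k|^2-|\beta_k|^2=1$. After a time shift we find that $A_\tau=D_zz^+(\tau,0)$ is diagonal:
\begin{equation}\label{eq:A}
(A_\tau z)_k=\alpha_kz_k+\beta_ke^{2i\omega_k\tau}\bar z_k .
\end{equation}

\begin{definition}\label{def:adm}
The number $\kappa>\lambda$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(G1)] The frequencies $\omega_k$, $k\ge1$, are rationally independent.
\item[(G2)] $\beta_k\neq0$ for every $k\ge1$.
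\item[(G3)] For $k=1$, equation \eqref{eq:var} has a real solution $w^{(1)}$, either even or odd in $t$, such that
\[
\int_{-T}^TV'''(q_0(t))\,w^{(1)}(t)\,e^{i\kappa t}\,dt\ne0 .
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:generic}
All but countably many $\kappa>\lambda$ are admissible.
\end{proposition}

We prove this in Section~\ref{sec:lengths}. For the rest of the present section $\kappa$ is admissible. We scale $w^{(1)}$ so that its incoming amplitude $y^0_1$ has modulus one, and put $y^0=y^0_1e_1$. The symplectic form in the variables $z$ is $\Omega(v,v')=2\Im\sum\bar v_kv'_k$.

\begin{lemma}[Scattering map]\label{lem:scattering}
There are $a_0>0$, a ball $B_0\subset X^{1/2}$ centered at $y^0$, and a smooth function $\tau(a,y)$ on $(-a_0,a_0)\times B_0$ with $\tau(0,y^0)=0$, such that the maps
\[
S_a(y)=a^{-1}z^+(\tau(a,y),ay)
\]
have the following properties.
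\begin{enumerate}
\item $S_a(y)=y+K(a,y)$, where $K$ is smooth with values in $X^{5/2}$, including at $a=0$. Its derivatives up to order three are bounded.
\item For $a>0$ and $y\in B_0\cap X^1$, the pair $(\tau(a,y),ay)$ is a transverse homoclinic, and $\|S_a(y)\|=\|y\|$. There is also a transverse homoclinic from a point of $\cT(aS_a(y))$ to a point of $\cT(ay)$, whose $z$-component visits the same tori in reverse order.
\item For $a>0$, the map $S_a$ preserves $\Omega$, and $DS_a(y)$ is invertible on $X^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Psi} and the density of $X^1$ in $X^{1/2}$, the function $\Psi$ and its $z$-derivative vanish at $z=0$. So $\widehat\Psi(a,\tau,y)=a^{-2}\Psi(\tau,ay)$ extends smoothly to $a=0$. By \eqref{eq:Psi} and \eqref{eq:A}, for a constant $\varphi_1$,
\[
\widehat\Psi(0,\tau,e^{i\varphi}e_1)
=-2\omega_1|\beta_1|\bigl(|\beta_1|+|\alpha_1|\cos(2\omega_1\tau-2\varphi+\varphi_1)\bigr).
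\]
Since $0<|\beta_1|<|\alpha_1|$, every zero of this function of $\tau$ is simple.

As $w^{(1)}$ is even or odd, its incoming and outgoing amplitudes have the same modulus. Thus $\widehat\Psi(0,0,y^0)=0$, and the implicit function theorem gives $\tau(a,y)$. After shrinking $a_0$ and $B_0$, we obtain (1) from the smoothness of excursions and the identity $z^+(\tau,0)=0$. We also obtain the first sentence of (2).

The equation is invariant under $u(t)\mapsto u(-t)$ in case (a), and under $u(t)\mapsto2\pi-u(-t)$ in case (b). This symmetry preserves the separatrix and all actions. It turns our homoclinic into a homoclinic with data $(\tilde\tau,0,a\tilde y)$, where
\[
\tilde y=\pm\overline{S_a(y)},\qquad be^{-\lambda(T+\tilde\tau)}=|\eta^+| .
\]
As $(a,y)\to(0,y^0)$, the point $(\tilde\tau,\tilde y)$ tends to $(0,\pm\overline{A_0y^0})$. This limit is a zero of $\widehat\Psi(0,\cdot,\cdot)$ of the form considered above, so it is simple in $\tau$. After shrinking $a_0$ and $B_0$ again, the reversed homoclinic is transverse.

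The flow preserves the symplectic form, which is the sum of $\Omega$ and a multiple of $d\xi\wedge d\eta$. Our homoclinics start on $\{\eta=0\}$ and end on $\{\xi=0\}$, where the second term restricts to zero. Hence $S_a$ preserves $\Omega$, and in particular $DS_a(y)$ is injective. By (1) it is a compact perturbation of the identity, so it is invertible.
\end{proof}

Let $\T'$ be the subgroup of $\T^{\mathbb N}$ that fixes the first mode, with normalized Haar measure $d\theta$. It preserves every ball centered at $y^0$. For an index $l\ge2$ and a finitely supported integer vector $\bm=(m_j)_{j\ge2}$, put
\begin{equation}\label{eq:G}
F(y)=|S_a(y)_l|^2,\qquad
G(y)=\int_{\T'}F(e^{i\theta}y)\,e^{-i\bm\cdot\theta}\,d\theta .
\end{equation}
The coefficients $G$ will take over the role of the Melnikov potential.

\begin{lemma}\label{lem:coeff}
After decreasing $a_0$, there are $k_0\ge2$ and $\rho,c>0$ such that the following hold for $0<a<a_0$ and $|y-y^0|_{1/2}<\rho a$.
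\begin{enumerate}
\item If $k\ge k_0$, $l=k+1$ and $\bm=e_k-e_{k+1}$, then
\[
|G(y)|\ge\frac{ca}k\,|y_k|\,|y_{k+1}| .
\]
\item If $2\le k\le k_0$, $l=k$ and $\bm=2e_k$, then $|G(y)|\ge c|y_k|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\rho<1$, and $a_0$ so small that the points $y$ in question lie in $B_0$.

(1) Let $k\ge2$, $v=\zeta e_k$ and $v'=\zeta'e_{k+1}$, with $|\zeta|=|\zeta'|=1$. We estimate
\begin{equation}\label{eq:hess}
D^2F[v,v']=2\Re\Bigl(\overline{(DS_av')_{k+1}}\,(DS_av)_{k+1}
+\overline{S_a(y)_{k+1}}\,(D^2K[v,v'])_{k+1}\Bigr).
\end{equation}
All constants below are independent of $a$, $\rho$ and $k$. The vectors $v,v'$ have $X^{1/2}$-norm $O(k^{1/4})$, and the $(k+1)$-st coordinate has norm $O(k^{-5/4})$ as a functional on $X^{5/2}$. By Lemma~\ref{lem:scattering}(1),
\[
(DS_av')_{k+1}=\zeta'+O(k^{-1}),\qquad(D^2K[v,v'])_{k+1}=O(k^{-3/4}).
\]
Since $K(0,y^0)$ is supported in mode $1$, we also have
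\[
S_a(y)_{k+1}=O(\rho ak^{-1/4}+ak^{-5/4}).
\]

It remains to compute $(DS_av)_{k+1}=(DKv)_{k+1}$. Let $Q_\tau=D^2_zz^+(\tau,0)$. Then
\[
S_a(y)=A_\tau y+\tfrac a2Q_\tau[y,y]+O(a^2),\qquad\tau=\tau(a,y).
\]
The vectors $A_\tau y^0$ and $Q_\tau[y^0,y^0]$ are supported in modes $1$ and $2$ for every $\tau$, and $A_\tau v$ is supported in mode $k$. So at $y=y^0$, to first order in $a$, neither the linear part nor the variation of $\tau$ contributes to mode $k+1$. Using the bounds on the derivatives of $K$, we get
\[
(DS_av)_{k+1}=a\sigma_k(\zeta)+O\Bigl(\frac{a^2+\rho a}k\Bigr),
\qquad\sigma_k(\zeta)=(Q_0[y^0,\zeta e_k])_{k+1}.
\]

Let $w^{(k)}$ be the solution of \eqref{eq:var} with incoming amplitude $\zeta$. The $(k+1)$-st coefficient $W$ of the second variation vanishes for $t\le-T$ and solves
\[
\ddot W+(\omega_{k+1}^2+U)W=-\tfrac1{\sqrt2}V'''(q_0)\,w^{(1)}w^{(k)} .
\]
Its outgoing amplitude is
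\[
\sigma_k(\zeta)=\frac{-i}{\sqrt{2\omega_{k+1}}}\int_{-T}^Te^{i\omega_{k+1}t}
\Bigl(UW+\tfrac1{\sqrt2}V'''(q_0)w^{(1)}w^{(k)}\Bigr)dt .
\]
Duhamel's formula and Gronwall's inequality give, on $[-T,T]$,
\[
w^{(k)}=\frac{\zeta e^{-i\omega_kt}+\bar\zeta e^{i\omega_kt}}{\sqrt{2\omega_k}}+O(k^{-3/2}),
\qquad W=O(k^{-3/2}).
\]
Now $\omega_{k+1}-\omega_k\to\kappa$, while the term with frequency $\omega_{k+1}+\omega_k$ is negligible by the Riemann--Lebesgue lemma. Hence, uniformly in $\zeta$,
\[
k\sigma_k(\zeta)\to c_*\zeta,\qquad
c_*=\frac{-i}{2\sqrt2\,\kappa}\int_{-T}^TV'''(q_0)w^{(1)}e^{i\kappa t}dt .
\]
By (G3), $c_*\neq0$. Substituting in \eqref{eq:hess}, we find
\begin{equation}\label{eq:hess2}
D^2F[v,v']=\frac{2a}k\Bigl(\Re(c_*\zeta\bar\zeta')+O(a+\rho+\epsilon_k)\Bigr),
\end{equation}
where $\epsilon_k\to0$ does not depend on $a$, $\rho$ or $y$.

The function $G$ vanishes when $y_k=0$ or $y_{k+1}=0$. Let $y^{s,t}$ be obtained from $y$ by multiplying $y_k$ by $s$ and $y_{k+1}$ by $t$. For $s,t\in[0,1]$ it lies in the same ball as $y$, and
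\[
G(y)=\int_0^1\!\!\int_0^1\partial_s\partial_tG(y^{s,t})\,ds\,dt .
\]
Inserting \eqref{eq:hess2} under the integral over $\T'$ gives
\[
G(y)=\frac ak\Bigl(c_*y_k\bar y_{k+1}+O(a+\rho+\epsilon_k)\,|y_k||y_{k+1}|\Bigr).
\]
This proves (1) when $k_0$ is large and $a_0,\rho$ are small. We now fix $k_0$.

(2) At $(a,y)=(0,y^0)$ we have $S_a(y)_k=0$ and $(DS_a\,\zeta e_k)_k=\alpha_k\zeta+\beta_k\bar\zeta$. So for $|\zeta|=1$,
\[
D^2F[\zeta e_k,\zeta e_k]=2|\alpha_k\zeta+\beta_k\bar\zeta|^2+O(a+\rho),
\]
with a constant that may depend on $k_0$. Expand $F$ in $y_k$ to second order, with integral remainder. The terms of order zero and one contain no harmonic $e^{2i\theta_k}$. Hence
\[
G(y)=\alpha_k\bar\beta_ky_k^2+O(a+\rho)|y_k|^2 .
\]
Only finitely many $k$ are involved, so (G2) gives (2) after we decrease $a_0$ and $\rho$.
\end{proof}

\subsection{Constructing the transition chain}

Write $z'=(z_k)_{k\ge2}$ and $\mu_0=\omega_1a_0^2$. The chain will run through the open union of tori
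\[
\cA=\bigl\{z\in X^1:\ z_1,\dots,z_{k_0}\ne0,\ \ |z'|_{1/2}<\rho|z_1|^2,\ \ \|z\|^2<\mu_0\bigr\}.
\]
The condition on $z'$ involves a norm weaker than the energy. It therefore allows $z'$ to carry almost all the energy, provided that its frequency is high.

Every torus in $\cA$ contains points $ay$ with $a=|z_1|$ and $y_1=y^0_1$, and Lemma~\ref{lem:coeff} applies to them. For $\mu<\mu_0$ and $\bar a>0$ put
\[
\cD(\mu,\bar a)=\{z\in\cA:\ \|z\|^2=\mu,\ |z_1|<2\bar a\},
\]
\[
\cO(\mu,\bar a)=\bigl\{z\in X^1:\ |z|_{1/2}<C_1\bar a,\ \ \bigl|\|z\|^2-\mu\bigr|<C_1\bar a\bigr\}.
\]
By \eqref{eq:gain} we can fix $C_1$, independent of $\mu$ and $\bar a$, so that the homoclinics of Lemma~\ref{lem:scattering} issuing from such points $ay\in\cD(\mu,\bar a)$ are inside $\cO(\mu,\bar a)$.

\begin{proposition}[Transition chain]\label{prop:chain}
Let $z^t$, $t\in[0,1]$, be a path in $\cA$ with $\|z^t\|^2=\mu$ and $|z^t_1|\le\bar a$, and let $\epsilon>0$. Every thread with tip on $\cT(z^0)$ has a descendant inside $\cO(\mu,\bar a)$, reached after at least one excursion, which is a crossing with $z$-component within $\epsilon$ of $\cT(z^1)$.
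\end{proposition}

We first deduce Theorems~\ref{thm:cascade} and~\ref{thm:dense} from this proposition.

\begin{lemma}\label{lem:halve}
Let $\epsilon>0$. Every thread with tip $z\in\cA$ has a descendant inside $\cO(\|z\|^2,|z_1|)$, reached after at least one excursion, which is a crossing whose $z$-components $\tilde z$ satisfy
\[
\tilde z\in\cA,\qquad|\tilde z_1|<\tfrac23|z_1|,\qquad\bigl|\|\tilde z\|^2-\|z\|^2\bigr|<\epsilon .
\]
\end{lemma}

\begin{proof}
Let $a=|z_1|$ and $\mu=\|z\|^2$. Choose $N>k_0$ with $\mu\omega_N^{-1/2}<\rho^2a^4/64$. We move the actions along two segments, keeping the total energy fixed.

First multiply all the actions of $z'$ by $1-t$, and put the energy released in mode $N$. Along this segment $|z'|_{1/2}^2<\rho^2a^4$. Stop at a value $t<1$ for which $|z'|^2_{1/2}<\rho^2a^4/32$. Next move three quarters of the energy of mode $1$ to mode $N$. Along this segment $|z'|^2_{1/2}<\rho^2(a/2)^4$.

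Taking square roots of the actions gives a path in $\cA$ that ends at a point with $|z_1|=a/2$. Now apply Proposition~\ref{prop:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cascade}]
By Proposition~\ref{prop:generic}, $\kappa=2\pi n/L$ is admissible for all but countably many $L$. Choose $z^0\in\cA$ supported in the modes $1,\dots,k_0$, with $\|z^0\|^2=\mu$. Start from the thread
\begin{equation}\label{eq:initial}
\gamma_0(s)=(s\delta/3,\,0,\,z^0),\qquad0\le s\le1 .
\end{equation}
All its points have energy $\mu$. By \eqref{eq:linear}, the tip of every descendant thread satisfies $\|z\|^2=\mu$.

Iterating Lemma~\ref{lem:halve}, we obtain threads $\gamma_j$, nested compact intervals $J_j\subset[0,1]$ and times $t_j\to\infty$. The thread $\gamma_j$ is the image of $\gamma_0(J_j)$ at time $t_j$, and the first coordinates of the tips have moduli $a_j\to0$. Take $s\in\bigcap_jJ_j$. The solution starting at $\gamma_0(s)$ exists for all $t\ge0$, and
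\[
z(t)\in\cO(\mu,a_j)\qquad\text{for }t_j\le t\le t_{j+1}.
\]
Thus $|z(t)|_{1/2}\to0$ and $\|z(t)\|^2\to\mu$. Since $\|z\|^2=\frac12\av{w_t^2+w_x^2-\lambda^2w^2}$, the solution is a cascade of energy $\mu$.

For $t\le0$ the solution stays in $\cB$. Its initial data are trigonometric polynomials, so it is $C^\infty$ by persistence of regularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
The set
\[
\cN=\Bigl\{z\in\cA:\ \|z\|^2=\mu,\ \ |z_1|^2>\frac{\mu}{2\omega_1},\ \ |z'|_{1/2}<\frac{\rho\mu}{2\omega_1}\Bigr\}
\]
is nonempty and relatively open in the sphere. Its action vectors form a convex set. Choose a sequence $\hat z^j$, dense in $\cN$, in which each term occurs infinitely often.

Start from \eqref{eq:initial} with $z^0\in\cN$. Given a thread with tip in $\cN$, Proposition~\ref{prop:chain} provides a descendant thread with tip in $\cN$ and within $1/j$ of $\cT(\hat z^j)$. By \eqref{eq:linear} and Kronecker's theorem, the orbit of its endpoint $\gamma(0)$ passes within $2/j$ of $(0,0,\hat z^j)$ at some later time. The same holds for a short initial piece of the thread, and its image at that time is again a thread with tip in $\cN$. Repeat this for all $j$, and intersect the parameter intervals. The resulting solution accumulates on all of $\cN$.
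\end{proof}

We turn to the proof of Proposition~\ref{prop:chain}. It uses the following form of the tangency criterion for invariant sets; compare \cite{Bre70}.

\begin{lemma}\label{lem:average}
Let $\cZ$ be a closed subset of a Banach space and let $y_*\in\cZ$. Let $Y_\theta$, $\theta\in\T'$, be vector fields on a ball around $y_*$ that are uniformly bounded, uniformly Lipschitz, and continuous in $\theta$ at each point. Suppose that each integral curve of each $Y_\theta$ that meets $\cZ$ is contained in $\cZ$. If $\chi$ is a continuous real function on $\T'$, then the integral curve of $\int\chi(\theta)Y_\theta\,d\theta$ through $y_*$ lies in $\cZ$ for small times of both signs.
\end{lemma}

\begin{proof}
We may assume $|\chi|\le1$. Put $d=\dist(\cdot,\cZ)$. Follow the integral curve of $Y_\theta$ from a point of $\cZ$ that almost realizes $d(y)$. For $y$ near $y_*$ and small $s$, this gives
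\[
d(y+sY_\theta(y))\le(1+C|s|)\,d(y)+Cs^2 .
\]
Apply this successively with parameters $\theta_i$ and steps $sc_i$, where $\sum|c_i|\le1$. The composition of these steps differs from $y+s\sum c_iY_{\theta_i}(y)$ by $O(s^2)$, uniformly in the number of steps. Hence
\[
d\Bigl(y+s\sum c_iY_{\theta_i}(y)\Bigr)\le e^{C|s|}d(y)+C's^2 .
\]
Passing to the limit in Riemann sums, we get the same bound for the averaged field. Along its integral curves, in either direction of time, the upper Dini derivative of $d$ is therefore at most $Cd$. Gronwall's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Fix the thread, and abbreviate $\cO=\cO(\mu,\bar a)$ and $\cD=\cD(\mu,\bar a)$. Let $\cZ$ be the set of $z\in X^1$ such that, for every $\epsilon>0$, the thread has a descendant thread inside $\cO$ with tip within $\epsilon$ of $\cT(z)$. This is a closed union of tori, and it contains $z^0$. We shall show that $\cZ\cap\cD$ is open in $\cD$.

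\smallskip
\textbf{Step 1: a second family of rotations.}
Consider a torus in $\cZ\cap\cD$, and choose on it a point $ay_*$ with $a=|z_1|$ and $(y_*)_1=y^0_1$. Let $\cW$ be the set of $y\in X^1$ with $|y-y^0|_{1/2}<\rho a$ whose homoclinic $(\tau(a,y),ay)$ is inside $\cO$. It is open, and it contains the compact set $\T'y_*$. By Proposition~\ref{prop:shadow} and Lemma~\ref{lem:scattering}(2),
\begin{equation}\label{eq:iff}
ay\in\cZ\iff aS_a(y)\in\cZ\qquad\text{for }y\in\cW .
\end{equation}

Let $\mathsf R_jy=iy_je_j$ be the generator of the rotation of mode $j$, so that $dI_j[v]=\Omega(v,\mathsf R_jy)$. For $l\ge2$ define
\[
Y(y)=DS_a(y)^{-1}\mathsf R_lS_a(y).
\]
Since $DS_a^{-1}=\mathrm{id}-DK\circ DS_a^{-1}$, this is a smooth $X^1$-valued vector field on $\cW$. Along its integral curves $S_a(y)$ stays on one torus. So its flow preserves $\|y\|$ and, by \eqref{eq:iff}, the set $a^{-1}\cZ$. As $S_a$ preserves $\Omega$, we have
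\[
\Omega(Y,v)=-dF[v],
\]
with $F$ as in \eqref{eq:G}.

\smallskip
\textbf{Step 2: averaging.}
By compactness of $\T'y_*$, the fields $Y_\theta(y)=e^{-i\theta}Y(e^{i\theta}y)$ satisfy the hypotheses of Lemma~\ref{lem:average} for the set $a^{-1}\cZ$ near $y_*$. For $\zeta\in\C$ put
\[
Y^\zeta=\int_{\T'}\Re(\zeta e^{-i\bm\cdot\theta})\,Y_\theta\,d\theta .
\]
The integral curve of $Y^\zeta$ through $y_*$ lies in $a^{-1}\cZ$ for small times, and $\|y\|$ is constant along it. Moreover
\begin{equation}\label{eq:ham}
\Omega(Y^\zeta,v)=-\Re(\zeta\,dG[v]).
\end{equation}
Since $G(e^{i\theta}y)=e^{i\bm\cdot\theta}G(y)$ for $\theta\in\T'$, taking $v=\mathsf R_jy$ gives
\begin{equation}\label{eq:line}
dI_j[Y^\zeta]=m_j\Im(\zeta G),\qquad j\ge2 .
\end{equation}
So the vector $I'=(I_j)_{j\ge2}$ moves \emph{exactly} along a line in the direction $\bm$. The action $I_1$ is then determined by the energy.

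\smallskip
\textbf{Step 3: the rungs of the ladder.}
Identify a torus of $\cD$ with its vector $I'$. Then $\cD$ is a relatively open set of nonnegative sequences for the norm $\sum\omega_k|I_k|$, which defines the same topology on tori. We claim that a segment in $\cD$ that meets $\cZ$ is contained in $\cZ$, if its direction is
\[
e_k\quad(2\le k\le k_0)\qquad\text{or}\qquad e_k-e_{k+1}\quad(k\ge k_0).
\]
As $\cZ$ is closed, it suffices to show that its trace on a nontrivial such segment is relatively open. We apply Step 2, with the corresponding $l$ and $\bm$ from Lemma~\ref{lem:coeff}.

In the first case $I_k>0$ on $\cD$, so $G(y_*)\ne0$. The same holds in the second case if $I_kI_{k+1}>0$. By \eqref{eq:line}, for a suitable $\zeta$, we can then move in both directions.

There remains an endpoint at which exactly one of $I_k$ and $I_{k+1}$ vanishes. Call its index $j$. There $G(y_*)=0$, and the lower bound in Lemma~\ref{lem:coeff}(1) forces $dG(y_*)[e_j]\ne0$. By \eqref{eq:ham}, the $j$-th coordinate of $Y^\zeta(y_*)$ is nonzero for some $\zeta$. So $I_j$ becomes positive along the integral curve, which by \eqref{eq:line} covers a neighborhood of the endpoint in the segment. This proves the claim.

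\smallskip
\textbf{Step 4: openness.}
Let $I'\in\cZ\cap\cD$, and let $\tilde I'\in\cD$ be close to it. Using Step 3, first change $I_k$ to $\tilde I_k$ for $2\le k\le k_0$. Then treat $k=k_0+1,k_0+2,\dots$ in turn, with $d_k=\tilde I_k-I_k$. If $d_k>0$, raise $I_{k_0}$ by $d_k$, and pass this amount from $k_0$ to $k_0+1$, and so on up to $k$. If $d_k<0$, pass the amount $|d_k|$ down from $k$ to $k_0$, and remove it there.

All intermediate vectors are within $2\sum_k\omega_k|\tilde I_k-I_k|$ of $I'$. They therefore lie in $\cD$ when $\tilde I'$ is close enough to $I'$. The vectors obtained lie in $\cZ$ and converge to $\tilde I'$. Hence $\tilde I'\in\cZ$.

Thus $\cZ\cap\cD$ is open and closed in $\cD$, and $z^1\in\cZ$. Finally, choose $ay_*\in\cT(z^1)$ as in Step 1. By \eqref{eq:iff}, $aS_a(y_*)\in\cZ$. Proposition~\ref{prop:shadow}, applied to the reversed homoclinic, gives the required crossing.
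\end{proof}

\section{Genericity and analytic potentials}

\subsection{Admissible lengths}\label{sec:lengths}

Conditions (G2) and (G3) both follow from one lemma.

\begin{lemma}\label{lem:volterra}
Let $P$ and $g$ be smooth functions on $[-T,T]$, with $g\not\equiv0$. Let $w_\nu$ solve
\[
\ddot w+(\nu^2+P)w=0,\qquad w(-T)=1,\quad\dot w(-T)=i\nu .
\]
Then $\nu\mapsto\int_{-T}^Tg(t)w_\nu(t)e^{i\nu t}dt$ is entire and not identically zero.
\end{lemma}

\begin{proof}
The function is entire because $w_\nu$ is entire in $\nu$. Translate the interval to $[0,2T]$; this multiplies the function by an exponential. By \cite[Theorem~1.2.1]{Mar86}, there is a continuous kernel $M$, independent of $\nu$, with
\[
w_\nu(t)=e^{i\nu t}+\int_{-t}^tM(t,s)e^{i\nu s}ds .
\]
Substituting $s=2r-t$, our function becomes
\[
\int_0^{2T}e^{2i\nu r}\Bigl(g(r)+2\int_r^{2T}M(t,2r-t)g(t)\,dt\Bigr)dr .
\]
If it vanishes identically, so does the expression in parentheses. Gronwall's inequality then gives $g=0$.
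\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Consider a nontrivial finite sum $\sum n_k\omega_k(\kappa)$ with integer coefficients, and let $j$ be the smallest index with $n_j\ne0$. The sum is analytic for $\kappa>\lambda/j$, and its derivative is unbounded as $\kappa\downarrow\lambda/j$. So it has at most countably many zeros. There are countably many such sums, which takes care of (G1).

Let $w$ be the solution of \eqref{eq:var} equal to $e^{i\omega_kt}$ for $t\le-T$. Integrating the identity
\[
\frac d{dt}\bigl(e^{i\omega_kt}(\dot w-i\omega_kw)\bigr)=-Uwe^{i\omega_kt}
\]
gives $2i\omega_k\beta_k=\int Uwe^{i\omega_kt}dt$. By Lemma~\ref{lem:volterra} with $P=g=U$, the number $\beta_k$ vanishes only when $\omega_k$ lies in a fixed countable set. Each $\omega_k$ is strictly increasing in $\kappa$, so (G2) fails for at most countably many $\kappa$.

For $k=1$, equation \eqref{eq:var} reads $\ddot w+(\kappa^2+V''(q_0))w=0$. Apply Lemma~\ref{lem:volterra} with $P=V''(q_0)$ and $g=V'''(q_0)$. For all but countably many $\kappa$, some complex solution makes the integral in (G3) nonzero. That solution is a linear combination of a real even solution and a real odd solution, and one of these satisfies (G3).
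\end{proof}

\subsection{Entire potentials}\label{sec:analytic}

In case (b) each excursion advances the mean by $2\pi$, so the solution never returns to a part of the potential that it has left. This allows a successive approximation in the manner of Carleman. We use Mergelyan's theorem \cite[Theorem~20.5]{Rud87}: on a compact subset of $\C$ with connected complement, a continuous function that is holomorphic in the interior is a uniform limit of polynomials.

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Choose a potential $V$ of type (b) at $C^3$-distance less than $\epsilon/2$ from $\cos u-1$, and fix $n$ with $\kappa>\lambda$. By rescaling time, $\kappa$ is admissible for $cV$ exactly when $\kappa/\sqrt c$ is admissible for $V$. Replacing $V$ by $cV$ with $c$ close to $1$, we may therefore assume that $\kappa$ is admissible.

We now regard $u$ as real valued, so that there is a copy of $\cB$ at each saddle $2\pi m$. Start from the thread \eqref{eq:initial}, with $V_0=V$, $J_0=[0,1]$ and $t_0=m_0=0$. We construct smooth potentials $V_j$, nested compact intervals $J_j$, increasing times $t_j$ and increasing integers $m_j$. With $R_j=2\pi m_j-2$, they will have the following properties.
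\begin{enumerate}
\item[(i)] For $j\ge1$, the potential $V_j$ equals a real polynomial $P_j$ on $[-R_j,R_j]$, and equals $V$ outside $[-R_j-1,R_j+1]$.
\item[(ii)] The time-$t_j$ map for $V_j$ sends $\gamma_0(J_j)$ to a thread $\gamma_j$ in the box at $2\pi m_j$, with tip $z^j\in\cA$.
\end{enumerate}
Write $a_j=|z^j_1|$, and let $E_j=\|z^j\|^2$, so that $E_0=\mu$.

Suppose that stage $j$ is complete. Apply Lemma~\ref{lem:halve} to $\gamma_j$, for the potential $V$. The connecting orbits stay in $\{u\ge2\pi m_j-\delta\}$, where $V_j=V$, so they are also orbits for $V_j$. We obtain a compact interval $J'\subset J_j$ and a time $t_{j+1}\ge t_j+2T$ at which the image of $\gamma_0(J')$ is a crossing. It lies in the box at $2\pi m_{j+1}$, for some $m_{j+1}>m_j$, and its $z$-components satisfy
\begin{equation}\label{eq:open}
z\in\cA,\qquad|z_1|<\tfrac23a_j,\qquad\bigl|\|z\|^2-E_j\bigr|<2^{-j-2}\mu .
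\end{equation}

These are open conditions. The solutions on $[0,t_{j+1}]$ issuing from the compact set $\gamma_0(J')$ depend continuously on the potential. So there is $\epsilon_j>0$ such that, for any smooth potential within $2\epsilon_j$ of $V_j$ in $C^3(\R)$, these solutions move by less than $2^{-j}$ in $H^1\times L^2$ and still end on a crossing that satisfies \eqref{eq:open}. We take $\epsilon_0\le\epsilon/4$ and $\epsilon_j\le\epsilon_{j-1}/2$.

Consider the union of the disc $\{|u|\le R_j\}\subset\C$ and the segment $[-R_{j+1}-1,R_{j+1}+1]$; for $j=0$ omit the disc. By (i), the function equal to $P_j'''$ on the disc and to $V_j'''$ on the segment satisfies the hypotheses of Mergelyan's theorem. Approximate it by a polynomial, take the real parts of the coefficients, and integrate three times. This gives a real polynomial $P_{j+1}$ within $2^{-j}$ of $P_j$ on the disc, and as close as we wish to $V_j$ in $C^3$ on the segment.

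Glue $P_{j+1}$ to $V_j$ with a cutoff that equals $1$ on $[-R_{j+1},R_{j+1}]$ and is supported in the segment. We obtain a potential $V_{j+1}$ that satisfies (i) and is within $\epsilon_j$ of $V_j$. The crossing for $V_{j+1}$ contains a thread, which defines $J_{j+1}\subset J'$. This completes the induction.

The polynomials $P_j$ converge locally uniformly on $\C$ to a real entire function $\widetilde V$. On $\R$ it is the limit of the $V_j$, so it is within $2\epsilon_j$ of $V_j$ for every $j$. In particular $\|\widetilde V-(\cos u-1)\|_{C^3}<\epsilon$.

Take $s\in\bigcap_jJ_j$. On $[t_j,t_{j+1}]$, the solution for $\widetilde V$ starting at $\gamma_0(s)$ is within $2^{-j}$ of a solution whose $z$-component lies in $\cO(E_j,a_j)$. By \eqref{eq:open}, $a_j\to0$, and $E_j$ converges to a limit that is at least $\mu/2$. So this solution is a cascade.
\end{proof}

\appendix

\section{Shadowing a transverse homoclinic}\label{sec:shadowing}

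This is Arnold's argument \cite{Arn64} for transition tori. Only one direction is unstable, so the intermediate value theorem is enough. We use Kronecker's theorem in the following form. If the $\omega_k$ are rationally independent, then $\{e^{-i\omega t}z:t\ge t_0\}$ is dense in $\cT(z)$ for every $z\in X^1$ and every $t_0$. This follows from the finite-dimensional statement, because the tail of $z$ is small in norm.

\begin{proof}[Proof of Proposition~\ref{prop:shadow}]
Let $(\tau_0,z)$ be the transverse homoclinic. Since $\partial_\tau\Psi\ne0$ and $\eta^+\ne0$, the function $\xi^+$ changes sign at $\tau_0$. Choose $\tau_1<\tau_0<\tau_2$ close to $\tau_0$, and then $\epsilon'>0$ small. By continuity, the excursions with data
\begin{equation}\label{eq:data}
(\tau,\eta,\tilde z),\qquad\tau\in[\tau_1,\tau_2],\quad|\eta|<\epsilon',\quad\|\tilde z-z\|<2\epsilon'
\end{equation}
have the following properties.
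\begin{itemize}
\item Their $z$-components stay in $\cO$.
\item They end in the interior of $\cB$, with $z$-component within $\epsilon$ of $\cT(z^+)$.
\item The coordinate $\xi^+$ has one sign for $\tau=\tau_1$, and the opposite sign for $\tau=\tau_2$.
\end{itemize}
We may also assume that the $2\epsilon'$-neighborhood of $\cT(z)$ lies in $\cO$.

Let $\gamma(s)=(\xi(s),\eta(s),z(s))$ be a thread whose tip $z(0)$ is within $\epsilon'$ of $\cT(z)$. After restricting it, we may assume $\|z(s)-z(0)\|<\epsilon'$ for all $s$. By Kronecker's theorem there are arbitrarily large $t$ with
\[
\|e^{-i\omega t}z(0)-e^{i\omega T}z\|<\epsilon' .
\]
Choose such a $t$ with $\delta e^{-\lambda t}<\epsilon'$ and $\xi(1)e^{\lambda t}>\delta$.

As $\xi(0)=0$, there is a subinterval on which
\[
\xi(s)e^{\lambda t}=be^{-\lambda(T+\tau(s))},
\]
where $\tau(s)$ is continuous, stays in $[\tau_1,\tau_2]$, and takes the values $\tau_2$ and $\tau_1$ at the two ends. For these $s$, the orbit of $\gamma(s)$ stays in $\cB$ during $[0,t]$ by \eqref{eq:linear}, and its $z$-component stays in $\cO$. At time $t$ it begins an excursion with data of the form \eqref{eq:data}. The image of the subinterval at time $t+2T$ is the required crossing.
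\end{proof}

\end{document}
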